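\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\TT{\mathbb{T}}
\newcommand\PP{\mathbb{P}}
\newcommand\EE{\mathbb{E}}
\newcommand\eps{\varepsilon}
\newcommand\bu{\mathbf{u}}
\newcommand\bt{\mathbf{t}}
\newcommand\bp{\mathbf{p}}
\newcommand\bal{\boldsymbol{\alpha}}
\newcommand\bth{\boldsymbol{\theta}}
\newcommand\avg[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Differentiability and H\"older spectra of self-affine functions in several independent bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Allaart's theorems on the differentiability and the H\"older spectrum of a self-affine function are extended to tuples and to sums of such functions, defined in any number of pairwise multiplicatively independent bases. We give an explicit expression for the Hausdorff dimension of the set where all the H\"older exponents take prescribed values. The expression is always a lower bound. It is exact in an explicit range of exponents, and exact for all exponents after almost every translation of the functions. The proof rests on an entropy estimate which also yields Furstenberg's intersection bound for any number of bases.
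\end{abstract}

\section{Introduction}

Lax \cite{Lax} found in 1973 that P\'olya's triangle-filling curve passes through three regimes of differentiability as the triangle changes shape, and Okamoto \cite{Okamoto} later met the same regimes in a family of real functions. Allaart \cite{A18} placed both examples in one class. For this class he proved the trichotomy, found the dimensions of the exceptional sets, and computed the H\"older spectrum.

The regularity of P\'olya's curve at $x$ is governed by the binary digits of $x$, and that of Okamoto's function by the ternary digits. The theorems of \cite{A18} therefore do not tell us how many points of differentiability the two functions share, or what the spectrum of their sum is. This article addresses such questions for any number of bases.

We call a nonconstant continuous function $f:[0,1]\to\RR^d$ {\em self-affine in base $m$} if $f(0)\neq f(1)$ and
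\[
f\Big(\frac{x+i}{m}\Big)=S_i(f(x)),\qquad x\in[0,1],\quad i=0,\dots,m-1,
\]
where the $S_i$ are similitudes with ratios $\lambda_i\in[0,1)$, not all equal to $1/m$. These are the functions of \cite{A18} with equal subintervals and zero signature, for which that paper determines the pointwise H\"older spectrum.

\begin{example}
P\'olya's curve with angle $\vartheta$ has base $2$ and ratios $(\sin\vartheta,\cos\vartheta)$. The Riesz--Nagy function has base $2$ and ratios $(a,1-a)$. Okamoto's function has base $3$ and ratios $(a,|1-2a|,a)$; for $a=1/2$ it is the Cantor function.
\end{example}

The {\em pointwise H\"older exponent} $\alpha_f(x)$ is the supremum of those $\alpha$ for which $|f(y)-P(y)|=O(|y-x|^\alpha)$ with some polynomial $P$ of degree less than $\alpha$. We write $E_f(\alpha):=\{x:\alpha_f(x)=\alpha\}$. The {\em H\"older spectrum} is the map $\alpha\mapsto\dim_H E_f(\alpha)$.

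Differentiability and spectra have also been studied for functions with shears \cite{A20,Dubuc}, for affine maps $S_i$ \cite{BKK}, and for distribution functions of Gibbs measures \cite{AJ,JS}. Each of these papers works with a single coding of the interval, as does the theory of mixed spectra in \cite{BSS}. Joint spectra of several functions are discussed by Jaffard et al.~\cite{JSW}. Two rules compete in that subject: codimensions add, or the intersection is as large as the smallest of the sets. Both appear in our formula.

With independent bases the question becomes one of transversality. Furstenberg \cite{F70} conjectured an upper bound for the dimension of the intersection of a $\times2$-invariant and a $\times3$-invariant closed set. Shmerkin \cite{Shmerkin} and Wu \cite{Wu} proved it, and Austin \cite{Austin} gave another proof. For more bases, Corso and Shmerkin \cite{CS} bound the slices of a product of invariant sets by hyperplanes. We need two further things: the upper bound for slices by lines, with any number of bases, and a lower bound valid on every line. We know of no earlier proof of either.

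Both are derived from Proposition \ref{prop:entropy}. Its proof follows the plan of Hochman \cite{Hochman} and Shmerkin \cite{Shmerkin}, in which self-similarity prevents a convolution from increasing entropy. The growth of entropy under repeated sums goes back to Lindenstrauss, Meiri and Peres \cite{LMP}, and we use Hochman's Berry--Esseen argument for it. Conditionally independent resampling is borrowed from the entropic Balog--Szemer\'edi--Gowers lemma of Tao \cite{Tao}. The new step is to form the sums among the integers that code positions along the line, and only then to map them into the transverse torus.

\section{Main results}

Let $f$ be self-affine in base $m$. Among the numbers $-\log_m\lambda_i$ with $\lambda_i>0$, let $\alpha_{\min}$ be the least, $\alpha_{\max}$ the greatest, and $\hat\alpha$ the arithmetic mean. Put
\[
\beta(q):=\log_m\sum_{\lambda_i>0}\lambda_i^q,\qquad \beta^*(\alpha):=\inf_{q\in\RR}\{\alpha q+\beta(q)\}.
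\]
By \cite[Theorems 2.5 and 2.7]{A18},
\begin{equation}\label{eq:allaart}
\dim_H E_f(\alpha)=\beta^*(\alpha),\qquad \alpha_{\min}\le\alpha\le\alpha_{\max}.
\end{equation}
Consider the probability vectors $p_i=\lambda_i^qm^{-\beta(q)}$ (with $p_i=0$ if $\lambda_i=0$), together with their limits as $q\to\pm\infty$. For each $\alpha\in[\alpha_{\min},\alpha_{\max}]$, exactly one of them satisfies $-\sum p_i\log_m\lambda_i=\alpha$. Call it $\bp(\alpha)$. Then $\beta^*(\alpha)=-\sum p_i\log_m p_i$, and we define
\[
\sigma(\alpha):=-\log_m\max_i p_i\in[0,\beta^*(\alpha)].
\]
Both $\beta^*$ and $\sigma$ are continuous, and they increase as $\alpha$ moves toward $\hat\alpha$.

From now on $m_1,\dots,m_k\ge2$ are integers with $\log m_i/\log m_j$ irrational for $i\ne j$, and $f_j$ is self-affine in base $m_j$. A subscript $j$ refers to $f_j$. We assume that the ratios of $f_2,\dots,f_k$ are positive. Let $\TT:=\RR/\ZZ$. For $\bth=(\theta_2,\dots,\theta_k)\in\TT^{k-1}$ and $\theta_1:=0$, put
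\[
g_j(x):=f_j(x+\theta_j\bmod 1),\qquad E(\bal):=\bigcap_{j=1}^k E_{g_j}(\alpha_j).
\]
The finitely many $x$ with $x+\theta_j\in\ZZ$ for some $j$ are disregarded. The case of greatest interest is $\bth=0$.

\begin{theorem}\label{thm:joint}
Let $\alpha_j\in[\alpha_{j,\min},\alpha_{j,\max}]$ for each $j$. Set $\alpha^{(i)}_i:=\alpha_i$ and $\alpha^{(i)}_j:=\max\{\alpha_j,\hat\alpha_j\}$ for $j\ne i$, and let
\begin{equation}\label{eq:D}
D(\bal):=\min_{1\le i\le k}\ \sum_{j=1}^k\beta_j^*\big(\alpha_j^{(i)}\big)-(k-1).
\end{equation}
\begin{enumerate}[(i)]
\item For every $\bth$ and every $\bal$, $\dim_H E(\bal)\ge D(\bal)$.
\item If $\sum_j\sigma_j(\alpha_j^{(i)})\ge k-1$ for some $i$ attaining the minimum in \eqref{eq:D}, then $\dim_H E(\bal)=D(\bal)$ for every $\bth$.
\item There is a set $\Theta\subset\TT^{k-1}$ of full measure such that, for $\bth\in\Theta$ and every $\bal$, the set $E(\bal)$ has dimension $D(\bal)$ if $D(\bal)\ge0$, and is empty otherwise.
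\end{enumerate}
\end{theorem}

For $k=1$ the condition in (ii) always holds, and the theorem reduces to \eqref{eq:allaart}. When all ratios are positive, the condition holds in a neighborhood of $(\hat\alpha_1,\dots,\hat\alpha_k)$, and \eqref{eq:D} reads
\[
1-D(\bal)=\sum_{j:\,\alpha_j>\hat\alpha_j}\big(1-\beta_j^*(\alpha_j)\big)+\max_{j:\,\alpha_j<\hat\alpha_j}\big(1-\beta_j^*(\alpha_j)\big),
\]
an empty maximum being $0$. Unusual smoothness must persist at all scales, so its costs add. Unusual roughness is needed only at occasional scales, where the functions can take turns.

We turn to the sum $F:=g_1+\dots+g_k$, all terms having values in the same $\RR^d$. Curves $(g_1,\dots,g_k)$ are included, by using orthogonal subspaces. In the next three statements we assume that the ratios of each $f_j$ are positive and not all equal.

\begin{proposition}\label{prop:sum}
For every $x$, $\alpha_F(x)=\min_j\alpha_{g_j}(x)$. Moreover, $F$ is differentiable at $x$ if and only if $g_j'(x)=0$ for every $j$.
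\end{proposition}

Let $\alpha_-:=\min_j\alpha_{j,\min}$, $\alpha_0:=\min_j\hat\alpha_j$ and $\alpha_+:=\min_j\alpha_{j,\max}$. For $\alpha_0\le\alpha\le\alpha_+$ put
\[
B(\alpha):=\sum_{j=1}^k\beta_j^*(\max\{\alpha,\hat\alpha_j\})-(k-1),
\]
and consider the condition
\begin{equation}\label{eq:condition}
\sum_{j=1}^k\sigma_j(\max\{\alpha,\hat\alpha_j\})\ge k-1\qquad\text{or}\qquad\bth\in\Theta.
\end{equation}
Let $\mathcal D(F)$ be the set where $F$ has a finite derivative, and $\mathcal D_\sim(F)$ its complement.

\begin{theorem}\label{thm:diff}
\begin{enumerate}[(i)]
\item If $\alpha_+\le1$, then $\mathcal D(F)$ is empty.
\item If $\alpha_0\le1<\alpha_+$, then $\mathcal D(F)$ is a null set and $\dim_H\mathcal D(F)\ge B(1)$, with equality if \eqref{eq:condition} holds for $\alpha=1$.
\item If $\alpha_0>1$, then $\mathcal D_\sim(F)$ is a null set of dimension $\max_j\beta_j^*(1)>0$.
\end{enumerate}
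\end{theorem}

\begin{theorem}\label{thm:spectrum}
The exponent $\alpha_F$ takes values in $[\alpha_-,\alpha_+]$.
\begin{enumerate}[(i)]
\item If $\alpha_-\le\alpha\le\alpha_0$, then $\dim_HE_F(\alpha)=\max_j\beta_j^*(\alpha)$.
\item If $\alpha_0\le\alpha\le\alpha_+$, then $\dim_HE_F(\alpha)\ge B(\alpha)$, with equality if \eqref{eq:condition} holds.
\end{enumerate}
\end{theorem}

\begin{example}
Take $\bth=0$, P\'olya's curve with $\vartheta=20^\circ$, and Okamoto's function with $a=0.6$. Their sets of differentiability have dimensions $\beta_1^*(1)\approx0.955$ and $\beta_2^*(1)\approx0.922$. Since $\sigma_1(1)+\sigma_2(1)\approx0.680+0.569>1$, the points where both are differentiable form a set of dimension exactly $\beta_1^*(1)+\beta_2^*(1)-1\approx0.877$.
\end{example}

\begin{example}
Let $f_1$ be the Cantor function and let $f$ have base $2$. By Theorem \ref{thm:joint}, the part of $E_f(\alpha)$ in the ternary Cantor set has dimension at least $\beta^*(\alpha)+\log_32-1$, with equality if $\sigma(\alpha)\ge1-\log_32$.
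\end{example}

\begin{remark}
We expect that $\dim_HE(\bal)=\max\{D(\bal),0\}$ for all $\bal$ and $\bth$. For a given $\bth$, such as $\bth=0$, we have not proved the upper bound outside the range in Theorem \ref{thm:joint}(ii). Nor do we treat the unequal subintervals and nonzero signatures allowed in \cite{A18}.
\end{remark}

The proofs give two statements about digits alone. For $k=2$, part (i) is the theorem of Shmerkin and Wu. For $k=1$, part (ii) is Eggleston's theorem \cite{Eggleston}.

\begin{theorem}\label{thm:digits}
\begin{enumerate}[(i)]
\item Let $A_j\subset[0,1]$ be closed and invariant under $x\mapsto m_jx\bmod1$, and let $\ell_j$ be nonconstant affine maps of $\RR$. Then
\[
\overline{\dim}_B\bigcap_{j=1}^k\ell_j^{-1}(A_j)\le\max\Big\{0,\sum_{j=1}^k\dim_HA_j-(k-1)\Big\}.
\]
\item Let $\bp_j=(p_{j,i})$ be probability vectors, and $d_j:=-\sum_ip_{j,i}\log_{m_j}p_{j,i}$. The numbers having digit frequencies $\bp_j$ in base $m_j$ for every $j$ form a set of Hausdorff dimension at least $\sum_jd_j-(k-1)$. Equality holds if $-\sum_j\log_{m_j}\max_ip_{j,i}\ge k-1$.
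\end{enumerate}
\end{theorem}

Section \ref{sec:prelim} contains notation and two lemmas. The entropy estimate is proved in Section \ref{sec:entropy}, and is turned into upper and lower counting bounds in Sections \ref{sec:upper} and \ref{sec:lower}. Section \ref{sec:proofs} deduces the results stated above.

\section{Preliminaries}\label{sec:prelim}

The case $k=1$ being known, let $k\ge2$, and put $b:=m_1$ and $r:=k-1$. For a word $w$ of digits in base $m$, let $I_w$ be the corresponding closed interval and $\lambda_w$ the product of the ratios. Let $y|n$ be the word formed by the first $n$ digits of $y\in\TT$.

\begin{lemma}\label{lem:exponent}
Let $f$ be self-affine in base $m$, let $0<y<1$, and put
$\Lambda_n(y):=\max\{\lambda_w:|w|=n,\ \operatorname{dist}(y,I_w)\le m^{-n}\}$. Then $\Lambda_n(y)$ is nonincreasing in $n$,
\[
\alpha_f(y)=\liminf_{n\to\infty}\frac{-\log_m\Lambda_n(y)}{n},
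\]
and $f'(y)=0$ if and only if $m^n\Lambda_n(y)\to0$. If all digits of $y$ have positive ratios, and the run of equal digits ending at position $n$ has length $o(n)$, then $\Lambda_n(y)$ may be replaced by $\lambda_{y|n}$ in the formula for $\alpha_f(y)$.
\end{lemma}

\begin{proof}
Monotonicity follows by deleting the last digit of $w$. The oscillation of $f$ on $I_w$ is $\lambda_w\operatorname{diam}f([0,1])$. Hence, up to constant factors, $\Lambda_n(y)$ lies between the oscillations of $f$ on the balls about $y$ of radii $m^{-n}$ and $2m^{-n}$. By \cite[Theorem 2.5]{A18}, $\alpha_f(y)$ is unchanged if only the constant polynomial $f(y)$ is allowed in its definition. This gives the next two claims. For the last one, a word adjacent to $y|n$ differs from it only in the final run and in one further digit.
\end{proof}

Let $U:=\prod_{j=2}^k(1/m_j,1]$. A {\em line} is a pair $(\bu,\bt)\in U\times\TT^r$. It assigns to $x\in[0,1)$ the points
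\[
y_1:=x,\qquad y_j:=t_j+xu_j\in\TT\quad(j\ge2),
\]
and $y_j$ is always expanded in base $m_j$. For $n\ge0$ let $n_1:=n$, and for $j\ge2$ let $n_j\ge0$ be the integer with $m_j^{n_j}b^{-n}u_j\in(1/m_j,1]$. Then
\begin{equation}\label{eq:sizes}
b^n/m_j<m_j^{n_j}<m_jb^n.
\end{equation}
Let $M_n(\bu)$ be the diagonal matrix with entries $m_j^{n_j}$, $j\ge2$, and put
\[
x_n:=b^{-n}\lfloor b^nx\rfloor,\qquad \bu_n:=b^{-n}M_n(\bu)\bu,\qquad \bt_n:=M_n(\bu)(\bt+x_n\bu).
\]
The pair $(\bu_n,\bt_n)$ is again a line. It assigns to $b^n(x-x_n)$ the points $y_j$ with their first $n_j$ digits deleted. If $K_{n,l}:=b^{n+l}(x_{n+l}-x_n)$ is the integer formed by the digits $n+1,\dots,n+l$ of $x$, then
\begin{equation}\label{eq:recursion}
\bt_{n+l}=M_l(\bu_n)\bt_n+K_{n,l}\,\bu_{n+l}\qquad\text{in }\TT^r.
\end{equation}

For an integer $Q\ge2$, call $\bu$ {\em $Q$-regular} if $\operatorname{dist}(\mathbf a\cdot\bu,\ZZ)>Q^{-2kr}$ for all $\mathbf a\in\ZZ^r$ with $0<|\mathbf a|_\infty\le Q$. Put $A:=2kr+r$.

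\begin{lemma}\label{lem:regular}
\begin{enumerate}[(i)]
\item If $\bu$ is $Q$-regular, then among any $Q^A$ consecutive integers $T$, only $O(Q^{A-r})$ have $T\bu$ in a given cube of side $1/Q$ in $\TT^r$.
\item $\displaystyle\limsup_{N\to\infty}\,\sup_{\bu\in U}\frac1N\#\{n<N:\bu_n\text{ is not $Q$-regular}\}=O(Q^{-k})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The indicator of the cube is at most $O(Q^{-r})$ times a translated product of Fej\'er kernels of degree less than $Q$. Expanding the kernels and summing the geometric series in $T$ bounds the count by $O(Q^{-r})(Q^A+Q^rQ^{2kr})$.

(ii) Taking logarithms identifies $U$ with the torus $\prod_{j\ge2}\RR/(\log m_j)\ZZ$. The map $\bu\mapsto\bu_1$ becomes translation by $-(\log b)(1,\dots,1)$. Let $\mathbb H$ be the closed group generated by this element, and $V\subset\RR^r$ its Lie algebra. No coordinate $v_j$ vanishes identically on $V$, since $\log b/\log m_j$ is irrational. No difference $v_i-v_j$ does so either. Otherwise the diagonal line would have compact image in the $(i,j)$ torus, and $\log m_i/\log m_j$ would be rational. So we can fix $\mathbf v\in V$ with $0,v_2,\dots,v_k$ distinct.

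Start at any point of the torus and move by $\tau\mathbf v$, $0\le\tau\le1$. On each of $O(1)$ subintervals, the corresponding point of $U$ is $(z_je^{v_j\tau})_j$ with $z_j\asymp1$. It is irregular only if $|p(\tau)|\le Q^{-2kr}$ for one of $O(Q^k)$ functions
\[
p(\tau)=a_1+\sum_{j\ge2}a_jz_je^{v_j\tau},
\]
with integers $a_j$ not all zero. By linear independence of the exponentials, $\sup_{[0,1]}|p|$ is bounded below. The Tur\'an--Nazarov inequality \cite{Nazarov} states that $\sup_{[0,1]}|p|\le C|E|^{-r}\sup_E|p|$ for measurable $E\subset[0,1]$, with $C$ depending only on $\mathbf v$. Hence the irregular $\tau$ have measure $O(Q^kQ^{-2k})$. The same bound holds for the closure of the irregular set in the torus, since it adds only points with some $u_j=1$.

Every weak limit of the empirical measures of $\bu_0,\dots,\bu_{N-1}$, with $\bu$ depending on $N$, is invariant under $\mathbb H$. Averaging over $\tau$ shows that it gives this closed set mass $O(Q^{-k})$, which proves (ii).
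\end{proof}

\section{An entropy estimate}\label{sec:entropy}

We write $H$ for Shannon entropy and $I$ for mutual information, with natural logarithms. Let $[\bt]_l$ be the cube containing $\bt$ in the grid of mesh $b^{-l}$ on $\TT^r$.

Suppose that for each $N$ in an infinite set of positive integers we are given a line and a random point $x\in[0,1)$. For bounded quantities $a_n$, which may depend on $N$, let $\avg{a_n}$ be the limit of $N^{-1}\sum_{n<N}a_n$ along a fixed free ultrafilter. Note that $\avg{a_{n+1}}=\avg{a_n}$. Let $h_{n,l}$ be the entropy of the conditional law of $K_{n,l}$ given $x_n$; it is a function of $x_n$.

\begin{proposition}\label{prop:entropy}
Suppose that, as $l\to\infty$,
\begin{enumerate}[(a)]
\item $e(l):=\avg{I(K_{n,l};x_n\mid[\bt_n]_l)}=o(l)$;
\item $\avg{\PP(h_{n,l}<2)}\to0$.
\end{enumerate}
Then, with $C_0:=2\sum_{j\ge2}\log(m_j+2)$,
\[
G(l):=\avg{H([\bt_n]_l)}\ge rl\log b-e(l)-C_0\qquad\text{for every }l\ge1.
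\]
\end{proposition}

\begin{proof}
{\em Step 1: subadditivity.} For given $n,l,l'$ write
\[
\Gamma:=[\bt_n]_l,\qquad X:=[\bt_n]_{l+l'},\qquad Y:=[\bt_{n+l}]_{l'},\qquad K:=K_{n,l}.
\]
Here $x_n$ determines $X$, and $X$ determines $\Gamma$. By \eqref{eq:sizes} and \eqref{eq:recursion}, the values of $\Gamma,K,Y$ leave at most $e^{C_0}$ possibilities for $X$. Hence
\[
H(Y)\ge I(K;Y\mid\Gamma)+H(Y\mid\Gamma,K)\ge I(K;Y\mid\Gamma)+H(X\mid\Gamma)-I(K;X\mid\Gamma)-C_0.
\]
Averaging gives
\begin{equation}\label{eq:subadditive}
0\le\avg{I(K;Y\mid\Gamma)}\le G(l)+G(l')-G(l+l')+e(l)+C_0.
\end{equation}
By iteration, $\limsup_{l'}G(l')/l'\le(G(l)+e(l)+C_0)/l$ for every $l$. In view of (a), the limit $\gamma:=\lim G(l)/l$ exists, and it suffices to prove $\gamma\ge r\log b$.

From now on $l=Al'$ and $l'\to\infty$. By (a) and \eqref{eq:subadditive},
\begin{equation}\label{eq:eta}
\eta_n:=I(K;X\mid\Gamma)+I(K;Y\mid\Gamma)\qquad\text{satisfies}\qquad\avg{\eta_n}=o(l).
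\end{equation}

\medskip
{\em Step 2: a signed sum.} Fix a large integer $h$, and put $w:=2h$ and $R:=b^w$. Let $X_0$ have the law of $X$. It determines $\Gamma$, on which all the following choices are conditioned. For $a=1,\dots,R$, first draw $(K_{2a-1},Y_a)$ from the law of $(K,Y)$ given $X=X_{a-1}$. Then draw $(K_{2a},X_a)$ from the law of $(K,X)$ given $Y=Y_a$. Each draw uses fresh randomness. Thus every triple $(X_{a-1},K_{2a-1},Y_a)$ or $(X_a,K_{2a},Y_a)$ has the law of $(X,K,Y)$. By the chain rule and the Markov property,
\begin{equation}\label{eq:correlation}
\sum_{a=1}^{2R}H(K_a\mid\Gamma)-H(K_1,\dots,K_{2R}\mid X_0)\le R\eta_n.
\end{equation}

Put $T:=K_1-K_2+\dots-K_{2R}$, so that $|T|<Rb^l$. Identifying cubes with their corners, we obtain from \eqref{eq:recursion}
\[
T\bu_{n+l}=M_l(\bu_n)(X_R-X_0)+O(Rb^{-l'})\qquad\text{in }\TT^r.
\]
If $\bu_{n+l}$ is $b^{l'}$-regular, then by Lemma \ref{lem:regular}(i) the pair $(X_0,X_R)$ leaves $O_R(b^{l-rl'})$ possibilities for $T$. By Lemma \ref{lem:regular}(ii), the other $n$ have density $o(1)$. Also $H(X_R\mid X_0)\le H(X\mid\Gamma)$, and the latter has average $G(l+l')-G(l)=\gamma l'+o(l)$. Therefore
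\begin{equation}\label{eq:T-upper}
\avg{H(T\mid X_0)}\le l\log b-(r\log b-\gamma)l'+o(l).
\end{equation}

\medskip
{\em Step 3: the sum has almost full entropy.} Let $K_a^i:=\lfloor b^{i-l}K_a\rfloor$ consist of the leading $i$ digits of $K_a$. Let $\mathcal F_i$ be generated by $X_0,K_1^i,\dots,K_{2R}^i$, and let $T_i:=\lfloor b^{i-l}T\rfloor$. For $h\le i\le l-w$ put
\[
\xi_{a,i}:=b^{-w}K_a^{i+w}-K_a^i\in[0,1),\qquad \Sigma_i:=\xi_{1,i}-\xi_{2,i}+\dots-\xi_{2R,i}.
\]
Since $Rb^{-w}=1$, the number $b^{i-l}T-\Sigma_i$ lies within $1$ of an $\mathcal F_i$-measurable integer.

Let $\pi_i$ be the law of $(\xi_{a,i})_a$ given $\mathcal F_i$. For any law $\pi$ of this vector, define
\[
\Psi(\pi):=H_\pi(\lfloor\Sigma_i\rfloor)-H_\pi(\lfloor b^{-h}\Sigma_i\rfloor)\ge0.
\]
This is a continuous function on a compact simplex, and it does not depend on $n$, $i$ or $l$. We have
\begin{equation}\label{eq:local}
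H(T_i\mid T_{i-h},X_0)\ge H(T_i\mid\mathcal F_i)-H(T_{i-h}\mid\mathcal F_i)\ge\EE\Psi(\pi_i)-O(1),
\end{equation}
with an absolute constant.

We compare $\pi_i$ with the product $\pi_i'$ of the laws $\nu_{a,i}$ of $\xi_{a,i}$ given $(\Gamma,K_a^i)$. Put
\[
J(i):=\sum_aH(K_a^i\mid\Gamma)-H(K_1^i,\dots,K_{2R}^i\mid X_0).
\]
The expected relative entropy of $\pi_i$ with respect to $\pi_i'$ is $J(i+w)-J(i)$. The same identity for one digit shows that $J$ is nondecreasing. Since $J(0)=0$, \eqref{eq:correlation} bounds the sum over $i$ of these expected relative entropies by $wR\eta_n$. By \eqref{eq:eta}, Pinsker's inequality and the uniform continuity of $\Psi$,
\begin{equation}\label{eq:pinsker}
\Big\langle\sum_i\EE|\Psi(\pi_i)-\Psi(\pi_i')|\Big\rangle=o(l).
\end{equation}

Given $\eps>0$, use (b) to choose $w_0$ so that $\eps_n:=\PP(h_{n,w_0}<2)$ satisfies $\avg{\eps_n}<\eps$, and suppose $w\ge w_0$. There is $\delta>0$, independent of $w$, such that $h_{n,w_0}\ge2$ implies $\operatorname{Var}(b^{-w}K_{n,w}\mid x_n)\ge\delta$. Indeed, a very small variance concentrates $K_{n,w_0}$ on three values, and $\log3<2$.

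Now $(\Gamma,K_a)$ has the law of $(\Gamma,K_{n,l})$, and $(\Gamma,K_{n,i})$ is a function of $x_{n+i}$. So the law of total variance gives $\EE\min\{1,\operatorname{Var}(\nu_{a,i})/\delta\}\ge1-\eps_{n+i}$. By Markov's inequality, with probability at least $1-2\eps_{n+i}$ the variance of $\Sigma_i$ under $\pi_i'$ lies between $\delta R$ and $R=b^{2h}$. In that event the Berry--Esseen theorem bounds the atoms of $\lfloor\Sigma_i\rfloor$ by $O(\delta^{-1/2}b^{-h})$, while $\lfloor b^{-h}\Sigma_i\rfloor$ has bounded variance and hence bounded entropy. Thus
\[
\EE\Psi(\pi_i')\ge(1-2\eps_{n+i})h\log b-O_\delta(1).
\]
The left sides of \eqref{eq:local} telescope, and their sum over $i$ is at most $hH(T\mid X_0)$. Together with \eqref{eq:pinsker}, this yields
\[
\avg{H(T\mid X_0)}\ge\big((1-2\eps)\log b-O_\delta(1/h)\big)l-o(l).
\]
Comparison with \eqref{eq:T-upper} gives $(r\log b-\gamma)/A\le2\eps\log b+O_\delta(1/h)$. Let $h\to\infty$, and then $\eps\to0$.
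\end{proof}

\section{The upper counting bound}\label{sec:upper}

A {\em weight} in base $m_j$ is a function $W_j$ from words to $[0,1]$ with $W_j(vw)\le W_j(v)W_j(w)$. Its {\em pressure} is
\[
P_j:=\lim_{n\to\infty}\frac1n\log_{m_j}\sum_{|w|=n}W_j(w).
\]
Put $c:=1+\max_jm_j$. A tuple of words with $|w_j|=n_j$ is {\em incident} to a line at level $n$ if, for some $x\in I_{w_1}$, each point $t_j+xu_j$ with $j\ge2$ lies within $cb^{-n}$ of $I_{w_j}$.

\begin{proposition}\label{prop:upper}
Uniformly over all lines, the sum of $\prod_jW_j(w_j)$ over the incident tuples of level $n$ is at most $b^{n\max\{0,\sum_jP_j-r\}+o(n)}$.
\end{proposition}

\begin{proof}
For $0\le K<b^n$ put
\[
\Omega_n(\bu,\bt,K):=\max_{x:\,\lfloor b^nx\rfloor=K}\ \prod_{j=1}^kW_j(y_j|n_j),\qquad Z_n:=\max_{\bu,\bt}\sum_K\Omega_n(\bu,\bt,K).
\]
Both maxima range over finitely many values. By \eqref{eq:sizes} there is a set of $O(1)$ points $\bt'$ near $\bt$ with the following property. For each incident tuple, with $x$ the left endpoint of $I_{w_1}$, one of the points $\bt'+x\bu$ lies in the interior of $\prod_{j\ge2}I_{w_j}$. Hence the sum in the proposition is $O(Z_n)$.

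Submultiplicativity of the weights gives
\begin{equation}\label{eq:submult}
\Omega_{n+l}(\bu,\bt,K_{0,n+l})\le\Omega_n(\bu,\bt,K_{0,n})\,\Omega_l(\bu_n,\bt_n,K_{n,l}).
\end{equation}
So $s:=\lim n^{-1}\log Z_n=\inf n^{-1}\log Z_n$ exists. We may assume $s>0$, and must show that $s\le(\sum P_j-r)\log b$.

For each $N$ take a line attaining $Z_N$, and let $x=Kb^{-N}$ with probability $\Omega_N(\bu,\bt,K)/Z_N$. Then $H(x)+\EE\log\Omega_N=\log Z_N\ge sN$. For $n+l\le N$, abbreviate $\Omega_l(\bu_n,\bt_n,K_{n,l})$ to $\Omega$. It is almost surely positive by \eqref{eq:submult}. Put
\[
\Phi_{n,l}:=h_{n,l}+\EE(\log\Omega\mid x_n).
\]
We shall repeatedly use Gibbs' inequality $H(\xi)+\EE\log\omega(\xi)\le\log\sum\omega$. It gives $\Phi_{n,l}\le\log Z_l=sl+o(l)$. On the other hand, by the chain rule, \eqref{eq:submult} and the bound $W_j\le1$, the sum of $\EE\Phi_{n,l}$ over the $n$ in any residue class modulo $l$ is at least $sN-2l\log b$. Thus
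\begin{equation}\label{eq:Phi}
\avg{\EE\Phi_{n,l}}\ge sl.
\end{equation}
Markov's inequality, applied to $\log Z_l-\Phi_{n,l}$, now shows that $\avg{\PP(\Phi_{n,l}<2)}\to0$. As $h_{n,l}\ge\Phi_{n,l}$, hypothesis (b) of Proposition \ref{prop:entropy} holds.

For a cube $\Gamma$ of level $l$, let $\Omega^*(\Gamma,K):=\max_{\bt'\in\Gamma}\Omega_l(\bu_n,\bt',K)$. A tuple attaining this maximum is incident to the line given by $\bu_n$ and a corner of $\Gamma$. It determines $K$, and it arises for only $O(1)$ cubes. Hence
\[
\sum_K\Omega^*(\Gamma,K)=O(Z_l),\qquad\sum_{\Gamma,K}\Omega^*(\Gamma,K)\le b^{l\sum P_j+o(l)}.
\]
Take $\Gamma=[\bt_n]_l$. The first bound gives $H(K_{n,l}\mid\Gamma)+\EE\log\Omega\le sl+o(l)$. Averaging and subtracting \eqref{eq:Phi}, we obtain hypothesis (a). The second bound gives
\[
H(\Gamma)+\EE\Phi_{n,l}\le H(\Gamma,K_{n,l})+\EE\log\Omega\le l\log b\sum_jP_j+o(l).
\]
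By Proposition \ref{prop:entropy} and \eqref{eq:Phi}, the left side has average at least $rl\log b+sl-o(l)$. Let $l\to\infty$.
\end{proof}

\section{The lower counting bound}\label{sec:lower}

Fix sets of digits $\mathcal A_j$ in base $m_j$, with $0,m_j-1\notin\mathcal A_j$ for $j\ge2$. Call $K<b^n$ {\em admissible} if its $n$ digits lie in $\mathcal A_1$. For a line and $x=Kb^{-n}$, let $\Delta_n(\bu,\bt,K)$ be the total number of digits of the words $y_j|n_j$, $j\ge2$, that lie outside the respective sets $\mathcal A_j$.

A carry passes only through the digits $0$ and $m_j-1$, which are counted already. This has two consequences. Changing one digit of $t_j$ changes $\Delta_n$ by at most $2$. Moving the points $y_j$ by $O(b^{-n})$ changes $\Delta_n$ by $O(1)$.

\begin{proposition}\label{prop:lower}
Suppose $s:=\sum_j\log_{m_j}\#\mathcal A_j-r>0$, and let $\eps>0$. For all large $n$ and every line, at least $b^{(s-\eps)n}$ admissible $K$ satisfy $\Delta_n(\bu,\bt,K)\le\eps n$.
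\end{proposition}

\begin{proof}
We may take $\eps<s$, and it is enough to reach the conclusion with $O(\eps)$ in place of $\eps$. Let $L$ be large, and $J:=\lceil b^{(s-\eps)L}\rceil$.

\medskip
{\em Step 1: most lines.} Fix $\bu$, and let $\mathcal N(\bt)$ be the number of admissible $K$ with $\Delta_L(\bu,\bt,K)=0$. Then $\int\mathcal N(\bt)\,d\bt\asymp b^{sL}$. Proposition \ref{prop:upper}, with $W_j$ the indicator of the words over $\mathcal A_j$, gives $\mathcal N\le b^{sL+o(L)}$. So $\mathcal G:=\{\bt:\mathcal N(\bt)\ge J\}$ has measure at least $e^{-o(L)}$, uniformly in $\bu$.

Consider the first $n_j$ digits of each $t_j$, with $n=L$. They form $n'\asymp L$ independent coordinates. Let $\mathcal B(\bu)$ be the set of $\bt$ that differ from every point of $\mathcal G$ in at least $\eps L$ of these coordinates. The bounded differences inequality \cite{McDiarmid}, applied to both tails of the Hamming distance from $\mathcal G$, gives $|\mathcal G|\,|\mathcal B(\bu)|\le\exp(-(\eps L)^2/n')$. Thus $|\mathcal B(\bu)|\le e^{-2\kappa L}$ for large $L$, with $\kappa>0$ independent of $L$ and $\bu$. Since $\mathcal B(\bu)$ is a union of boxes with sides comparable to $b^{-L}$, it meets at most $e^{-\kappa L}b^{rL}$ cubes of level $L$. For $\bt\notin\mathcal B(\bu)$, at least $J$ admissible $K$ satisfy $\Delta_L(\bu,\bt,K)\le2\eps L+O(1)$.

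\medskip
{\em Step 2: a random construction.} Given any line, we choose the digits of $x$ in blocks of length $L$. At a time $n$ divisible by $L$, let $\bt_n':=\bt_n+\zeta_n$, where $\zeta_n$ is uniform on $[0,b^{-L})^r$ and independent of the past. Choose $K_{n,L}$ uniformly among the $J$ admissible $K$ with the smallest values of $\Delta_L(\bu_n,\bt_n',K)$, breaking ties by size. Since $\zeta_n$ changes $\Delta_L$ by $O(1)$,
\begin{equation}\label{eq:good-block}
\Delta_L(\bu_n,\bt_n,K_{n,L})\le3\eps L\qquad\text{whenever }\bt_n\notin\mathcal B(\bu_n).
\end{equation}

We apply Proposition \ref{prop:entropy} with $b^L$ in place of $b$, which amounts to using only multiples of $L$ for $n$ and $l$. Each block value has conditional probability at most $1/J$. So $h_{n,l}\ge(l/L)\log J$, and (b) holds.

To check (a), let $\Gamma=[\bt_n]_l$, and reveal $\bt'_{n+i}$ and $K_{n+i,L}$ in turn for $i=0,L,\dots,l-L$. Once $\bt'_{n+i}$ is known, $K_{n+i,L}$ gives no further information about $x_n$. Given $\Gamma$ and the data revealed before it, $\bt'_{n+i}$ lies in a box with sides at most $b^{-L}+m_jb^{i-l}$, by \eqref{eq:recursion}. Given $x_n$ as well, it is uniform on a cube of side $b^{-L}$. Hence
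\[
I(K_{n,l};x_n\mid\Gamma)\le\sum_i\sum_{j\ge2}\log(1+m_jb^{i+L-l})\le2\sum_{j\ge2}m_j.
\]
This proves (a). The proposition gives $\avg{H([\bt_{nL}]_L)}\ge rL\log b-O(1)$, with a constant independent of $L$.

Let $\rho_n$ be the probability that $[\bt_{nL}]_L$ meets $\mathcal B(\bu_{nL})$. Then
\[
H([\bt_{nL}]_L)\le\log2+rL\log b-\rho_n\kappa L.
\]
So $\avg{\rho_n}=O(1/(\kappa L))<\eps$ once $L$ is large. Fix such an $L$. The estimate holds for every sequence of integers $N$ and of lines. Therefore $\sum_{n<N}\rho_n\le2\eps N$ for all large $N$ and every line.

By \eqref{eq:good-block}, and because later digits change the count in each block by $O(1)$, we have $\EE\Delta_{NL}(\bu,\bt,K_{0,NL})=O(\eps NL)$. With probability at least $1/2$, the count is at most twice this bound. No value of $K_{0,NL}$ has probability above $J^{-N}$, so this event contains at least $J^N/2$ values. Lengths not divisible by $L$ are reached by appending fewer than $L$ digits from $\mathcal A_1$.
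\end{proof}

For a probability vector $\bp$ on the digits of base $m_j$, write $d_j(\bp):=-\sum p_i\log_{m_j}p_i$.

\begin{lemma}\label{lem:cantor}
Let $(\bp_1^{(i)},\dots,\bp_k^{(i)})$ be finitely many tuples of probability vectors, with $\sum_jd_j(\bp_j^{(i)})-r\ge s>0$ for each $i$. For every line there is a set of $x$ of Hausdorff dimension at least $s$ such that, for each $j$:
\begin{enumerate}[(a)]
\item the limit points of the frequency vectors of $y_j|n$ lie in the convex hull of the $\bp_j^{(i)}$, and include every $\bp_j^{(i)}$;
\item the run of equal digits of $y_j$ ending at position $n$ has length $o(n)$;
\item every digit of $y_1$ lies in the support of some $\bp_1^{(i)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $d_j(\bp_j^{(i)})\ge s>0$. Fix $i$, a number $\eps>0$ and a large $w$. Let $\mathcal A_j$ be the set of nonconstant words of length $w$ over the support of $\bp_j^{(i)}$ whose frequency vectors are within $\eps$ of $\bp_j^{(i)}$. It has at least $m_j^{w(d_j(\bp_j^{(i)})-\eps)}$ elements. Apply Proposition \ref{prop:lower} in the bases $m_j^w$; every line for the old bases is a line for the new ones. Letting $\eps\to0$, we obtain numbers $\eps_n\to0$ with the following property. For large $n$, every $i$ and every line, at least $b^{(s-\eps_n)n}$ integers $K<b^n$ have digits in the support of $\bp_1^{(i)}$ and are such that $\lfloor b^nx\rfloor=K$ forces the frequency vector of each $y_j|n_j$ to be within $\eps_n$ of $\bp_j^{(i)}$.

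Now build $x$ in blocks of lengths $n_0,n_0+1,n_0+2,\dots$, with $n_0$ large. Assign an index $i$ to each block so that the positions assigned to each $i$ have upper density $1$. In each block choose uniformly among the integers just described, for the current line $(\bu_n,\bt_n)$. The length of a block is negligible compared with the total length before it. So the mass distribution principle gives dimension at least $s$. After discarding the countably many $b$-adic rationals, (a) and (c) are clear. Property (b) holds because no late block of $y_j$ is constant.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Except where another line is specified, we use $\bu=(1,\dots,1)$ and $\bt=\bth$. Let $\mu_j$ be the Bernoulli measure of a probability vector $\bp_j$, and let $\sigma_j:=-\log_{m_j}\max_ip_{j,i}$. Then $W_j(w):=\mu_j(w)m_j^{|w|\sigma_j}$ is a weight of pressure $\sigma_j$. If $\sum\sigma_j\ge r$, Proposition \ref{prop:upper} gives
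\begin{equation}\label{eq:mass}
\sum_{\text{incident tuples}}\ \prod_j\mu_j(w_j)\le b^{-rn+o(n)}.
\end{equation}
For arbitrary $\bp_j$, the same estimate holds for almost every $\bth$. Indeed, each tuple is incident for a set of $\bth$ of measure $O(b^{-rn})$, so Markov's inequality and the Borel--Cantelli lemma apply. Let $\Theta$ be the set of $\bth$ for which \eqref{eq:mass} holds whenever $p_{j,i}=\lambda_{j,i}^{q_j}m_j^{-\beta_j(q_j)}$ with all $q_j$ rational.

\begin{lemma}\label{lem:cover}
Let $a_j\in[\alpha_{j,\min},\alpha_{j,\max}]$, with $a_j<\hat\alpha_j$ for at most one $j$. Let $E^*$ be the set of $x$ at which each $\alpha_{g_j}(x)$ is finite, is at least $a_j$ if $a_j>\hat\alpha_j$, and is at most $a_j$ if $a_j<\hat\alpha_j$. If $\sum\sigma_j(a_j)\ge r$ or $\bth\in\Theta$, then $\dim_HE^*\le\sum\beta_j^*(a_j)-r$, where a negative bound means that $E^*$ is empty.
\end{lemma}

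\begin{proof}
If $a_j=\hat\alpha_j$, put $a_j':=a_j$ and $q_j:=0$. Otherwise choose $a_j'$ strictly between $a_j$ and $\hat\alpha_j$ so that $\bp_j(a_j')$ has a rational parameter $q_j$. This parameter has the sign of $\hat\alpha_j-a_j$. As $\sigma_j(a_j')\ge\sigma_j(a_j)$, estimate \eqref{eq:mass} holds for the vectors $\bp_j(a_j')$.

For $x\in E^*$, let $w_j$ be a word attaining $\Lambda_{n_j}(y_j)$ for the function $f_j$. These words form an incident tuple, and $\lambda_{w_j}>0$. By Lemma \ref{lem:exponent}, the inequality
\[
\mu_j(w_j)=\lambda_{w_j}^{q_j}m_j^{-n_j\beta_j(q_j)}\ge m_j^{-n_j(q_ja_j'+\beta_j(q_j))}=m_j^{-n_j\beta_j^*(a_j')}
\]
holds for all large $n$ if $q_j\le0$, and for infinitely many $n$ if $q_j>0$. At most one $q_j$ is positive, so for infinitely many $n$ it holds for all $j$ at once.

By \eqref{eq:mass}, at most $b^{n(\sum\beta_j^*(a_j')-r)+o(n)}$ incident tuples satisfy all these inequalities. Each confines $x$ to an interval of length $3b^{-n}$. Every point of $E^*$ lies in infinitely many of these intervals. This proves the bound with $a_j'$ in place of $a_j$. Let $a_j'\to a_j$.
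\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:joint}]
For (i) we may assume $D(\bal)>0$. Apply Lemma \ref{lem:cantor} with $\bp_j^{(i)}:=\bp_j(\alpha_j^{(i)})$ and $s=D(\bal)$. By Lemma \ref{lem:exponent}, the points obtained satisfy $\alpha_{g_j}(x)=\min_i\alpha_j^{(i)}=\alpha_j$. Parts (ii) and (iii) follow from (i) and Lemma \ref{lem:cover}, with $a_j=\alpha_j^{(i)}$ for a minimizing $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sum}]
Fix a degree $\nu$ and a small $c_1>0$. Consider the functions
\begin{equation}\label{eq:blowup}
z\mapsto\sum_j\kappa_jO_jf_j(t_j+u_jz),\qquad 0\le z\le1,
\end{equation}
where $\kappa_j\ge0$, $\max\kappa_j=1$, the $O_j$ are orthogonal, $c_1\le u_j\le1$, $0\le t_j\le1-u_j$ and $u_1=1$.

None of these is a polynomial. To see this, choose distinct numbers $a_j$, so close to the $\hat\alpha_j$ that $\sum\beta_j^*(a_j)>r$. Multiplying $t_j+u_jz$ by a power of $m_j$ brings its slope into $(1/m_j,1]$ and deletes only finitely many digits. So Lemmas \ref{lem:cantor} and \ref{lem:exponent} provide $z\in(0,1)$ with $\alpha_{f_j}(t_j+u_jz)=a_j$ for all $j$. At this point \eqref{eq:blowup} has the finite exponent $\min\{a_j:\kappa_j>0\}$. By compactness, the uniform distance from the functions \eqref{eq:blowup} to the polynomials of degree at most $\nu$ has a positive lower bound.

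Now fix $x$ and $j$. For large $n$, let $w$ attain $\Lambda_n(y_j)$ for $f_j$, and let $I:=I_w-\theta_j\bmod1$. For each $i\neq j$ take the $m_i$-adic grid, translated by $-\theta_i$, with mesh in $[|I|,m_i|I|)$. These grids cut $I$ into at most $k$ pieces. The longest piece contains a $b$-adic interval of length at least $|I|/(2kb)$. Rescale that interval to $[0,1]$. If $c_1$ was chosen small enough in terms of the bases, $F$ becomes a constant plus a multiple of a function \eqref{eq:blowup}, and the multiplier is at least a fixed multiple of $\lambda_w$. Hence, for every polynomial $P$ of degree at most $\nu$,
\[
\Lambda_n(y_j)=O\Big(\sup_{|x'-x|\le2m_j^{-n}}|F(x')-P(x')|\Big).
\]
By Lemma \ref{lem:exponent}, $\alpha_{g_j}(x)\ge\alpha_F(x)$, and $g_j'(x)=0$ if $F$ is differentiable at $x$. The reverse implications are immediate.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:diff} and \ref{thm:spectrum}]
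We use Proposition \ref{prop:sum} throughout. The range of $\alpha_F$ follows from Lemma \ref{lem:exponent}. For $\alpha\le\alpha_0$, the upper bound follows from \eqref{eq:allaart} and the inclusion $E_F(\alpha)\subset\bigcup_jE_{g_j}(\alpha)$. For the lower bound, apply Theorem \ref{thm:joint}(i) with $\alpha_j=\alpha$ for a maximizing $j$, and $\alpha_i=\hat\alpha_i$ for $i\ne j$.

For $\alpha\ge\alpha_0$, put $a_j:=\max\{\alpha,\hat\alpha_j\}$. Then
\[
E(a_1,\dots,a_k)\subset E_F(\alpha)\subset\{\alpha_F\ge\alpha\}\subset E^*,
\]
and Theorem \ref{thm:joint}(i) and Lemma \ref{lem:cover} complete the proof of Theorem \ref{thm:spectrum}. Since $E_F(1+\eps)\subset\mathcal D(F)\subset\{\alpha_F\ge1\}$ and $B$ is continuous, they also give the dimension statements in Theorem \ref{thm:diff}(ii).

The rest follows from $\mathcal D(F)=\bigcap_j\mathcal D(g_j)$ and \cite[Theorems 2.2 and 2.6]{A18}. These say that $\mathcal D(f_j)$ is empty if $\alpha_{j,\max}\le1$, is null if $\hat\alpha_j\le1$, and has a null complement of dimension $\beta_j^*(1)>0$ if $\hat\alpha_j>1$.
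\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:digits}]
(i) Regard the $A_j$ as subsets of $\TT$. After changing the signs of some pairs $(\ell_j,A_j)$, all slopes are positive. Multiplying $\ell_j$ by a power of $m_j$ preserves the condition $\ell_j(x)\in A_j$. Doing this first for $\ell_1$ and then for the others, we may assume that the vector of slopes relative to $\ell_1$ lies in $U$. Take $\ell_1(x)$ as the new variable. The intersection is bounded, so only finitely many lines need be considered.

Let $W_j(w):=1$ if $I_w$ meets $A_j$, and $W_j(w):=0$ otherwise. This is a weight. Its pressure is the box dimension of $A_j$, which equals $\dim_HA_j$ by \cite{F67}. Now apply Proposition \ref{prop:upper}.

(ii) The lower bound is Lemma \ref{lem:cantor} with a single tuple. For the upper bound, let $\mu_j$ be the Bernoulli measure with probabilities $(1-\eps)p_{j,i}+\eps/m_j$. The largest probability has not increased, so \eqref{eq:mass} holds. A point with the given frequencies satisfies $\mu_j(y_j|n_j)\ge b^{-n(d_j+\eps')}$ for large $n$, where $\eps'\to0$ with $\eps$. We conclude as in Lemma \ref{lem:cover}.
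\end{proof}

\end{document}
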